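\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\numberwithin{equation}{section}

\title{Limit Experiments of Stationary Gaussian Arrays}
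\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the limit experiments of triangular arrays of stationary Gaussian time series and lattice fields. We assume only that the true spectral measure varies at most polynomially on the scale of the Fourier frequencies, and that the alternatives remain contiguous when the sample is enlarged by a fixed proportion. Every limit is then the product of a Gaussian shift and countably many experiments in which a stationary Gaussian process is observed continuously on the unit cube, one for each exceptional frequency. We also prove a converse, a necessary and sufficient condition for the limit to be Gaussian, and a Whittle formula for the Gaussian factor. As an application, we obtain the joint limit law of the maximum likelihood estimator of all parameters of a Mat\'ern field under infill asymptotics in dimensions one to three, with or without a nugget.
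\end{abstract}

\noindent\emph{Keywords:} Concentration-compactness; infill asymptotics; limit experiment; local asymptotic normality; Mat\'ern field; maximum likelihood estimator; Toeplitz matrix

\section{Introduction}

Asymptotic optimality theory starts from the limit of the likelihood ratio process. For infinitesimal triangular arrays of independent observations, the possible limits are known. Each is the product of a Gaussian and a Poisson experiment, and a Lindeberg condition decides whether the Poisson factor is absent (\cite{LC86}, \cite{JMS85}). For stationary Gaussian observations, the general theory has been confined to the Gaussian limit. If $l_n$ is the log-likelihood of $n$ observations with spectral density $f_n^\theta$, one looks for rate matrices $R_n$ such that
\begin{equation}\label{eq:LAN}
l_n(\theta_0+R_na)-l_n(\theta_0)\stackrel{d}{\longrightarrow} a^T\xi-\tfrac12a^TIa,\qquad \xi\sim\cN(0,I),
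\end{equation}
where $I$ is the limit of the rescaled Whittle information $\frac n{4\pi}\int R_n^T\nabla\log f_n^{\theta_0}(\nabla\log f_n^{\theta_0})^TR_n\,d\la$. This \emph{local asymptotic normality} (LAN) holds for fixed spectral densities with a power-law singularity (\cite{CGLL13}, \cite{TYZ25}). \cite{CM25} extended it to arrays that obey a system of power-law bounds, and \cite{CS26} and \cite{SW26} established it for further infill models.

Several basic models are not LAN. Examples are autoregressions with a root local to unity (\cite{CW87}, \cite{P87}, \cite{J95}), moving averages with a unit root (\cite{DD96}, \cite{DS11}), and covariance models with a range parameter on a bounded domain (\cite{Z04}, \cite{ZZ05}). The known limits were derived from the special structure of each model. This leaves open which other limits can occur, and what separates LAN from its failure.

We answer both questions for stationary Gaussian arrays indexed by $\Z^d$. Theorem~\ref{thm:main} shows that every limit experiment has the form
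\begin{equation}\label{eq:product}
\cG(\Gamma)\otimes\bigotimes_{j}\cC(\si_j).
\end{equation}
Here $\cG(\Gamma)$ is a Gaussian shift experiment. In $\cC(\si_j)$, one observes a stationary generalized Gaussian process on $(0,1)^d$. Its spectral measure is obtained by magnifying the spectral measure of the array $n$ times around a single frequency. These factors take the place of the Poisson factor for independent observations, and Theorem~\ref{thm:lindeberg} is the corresponding Lindeberg criterion. Neither result requires a density, smoothness in the parameter or the frequency, or a rate of convergence. Theorem~\ref{thm:whittle} identifies $\Gamma$, and Theorem~\ref{thm:MLE} passes from the limit experiment to the global maximum likelihood estimator (MLE).

It is well known that a limit of Gaussian quadratic forms is the sum of a normal variable and an independent weighted chi-square series (see \cite{NP12}). Identifying the second part raises two difficulties. First, we must deduce from contiguity alone that this part is carried by isolated frequencies. We do so by smoothing the alternative in a way that leaves the law of the sample unchanged, and then extracting frequencies as in the concentration-compactness method of \cite{L84} and \cite{G98}. Second, we must exclude that information escapes to the boundary of the observation window. This follows from a density argument in the weighted spaces of \citet[Section~10.1]{H83}. No asymptotic expansion of an inverse Toeplitz matrix is needed. Magnified spectra at frequency zero are familiar as a modeling device (\cite{MW08}, \cite{DM21}). Our result shows that, together with their analogues at other frequencies, they account for all non-Gaussian limits under our assumptions.

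Our main application is the Mat\'ern field observed on a fine grid in a fixed domain. The joint asymptotics of its MLE go back to a conjecture of \citet[Section~6.7]{S99}, and efficient estimation with unknown smoothness is listed as an open problem by \cite{PBSO24}. For known smoothness, see \cite{Y91} and \cite{KS13}, and in the presence of a nugget, \cite{CSY00} and \cite{TZB21}. \cite{SW26} recently obtained the limit law for scale and smoothness when the other parameters are held fixed and there is no nugget. Corollary~\ref{cor:matern} estimates scale, smoothness, range and nugget jointly. The range estimator has a nondegenerate limit, which to our knowledge was previously identified only for the exponential covariance (\cite{ZZ05}). Corollaries~\ref{cor:fOU} and~\ref{cor:AR} treat the fractional Ornstein--Uhlenbeck and near-unit-root models of \cite{CM25} on both sides of the boundary of LAN.

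Section~\ref{sec:main} states the general results and Section~\ref{sec:appl} the applications. The corollaries are proved in Appendix~\ref{app:cor}. Appendix~\ref{app:tools} collects the tools, and Appendix~\ref{app:proofs} proves the results of Section~\ref{sec:main}.

\section{Structure of the Limit Experiments}\label{sec:main}

Fix $d\ge1$ and let $\T=(\R/2\pi\Z)^d$. We write $|\cdot|$ for the Euclidean distance from the origin in $\R^d$ or $\T$. Let $\cA$ be any set with a distinguished element $0$. One may think of $a\in\cA$ as the local parameter in \eqref{eq:LAN}. For each $a$ and $n$, let $(X_t)_{t\in\Z^d}$ be a centered stationary real Gaussian field with spectral measure $\mu_n^a$ and autocovariances $\gamma_n^a(t)=\int_\T e^{it\cdot\la}\,d\mu_n^a(\la)$.

Let $\P^a_{n,N}$ be the law of $(X_t)_{t\in\{0,\dots,N-1\}^d}$. The experiment of interest consists of the laws $\P_n^a=\P_{n,n}^a$, and we put $\ell_n(a)=\log d\P_n^a/d\P_n^0$. We say that it \emph{converges} to a given experiment if the finite-dimensional distributions of $\ell_n$ under $\P_n^0$ converge to those of the log-likelihood ratio process of that experiment. Finally, let
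\[
\mu_n=\mu_n^0,\qquad I_n(\la)=\la+[-\pi/n,\pi/n)^d,\qquad m_n(\la)=\mu_n(I_n(\la)).
\]
The \emph{cells} $I_k=I_n(2\pi k/n)$, $k\in(\Z/n\Z)^d$, partition $\T$. All conditions below are required only for large $n$.

\begin{assumption}[Temperedness]\label{ass:temp}
There are $K,s>0$ and positive numbers $\underline c(\delta)$, $\delta\in(0,1]$, such that for all $\la,\la'\in\T$ and every cube $J\subset I_n(\la)$ of side $\delta/n$,
\begin{equation}\label{eq:temp}
0<m_n(\la)\le K(1+n|\la-\la'|)^s\,m_n(\la'),\qquad \mu_n(J)\ge \underline c(\delta)\,m_n(\la).
\end{equation}
\end{assumption}

This holds for every doubling measure, such as $|\la|^\beta d\la$ with $\beta>-d$. It also holds for positive densities with $f_n(\la)\le K(1+n|\la-\la'|)^sf_n(\la')$, such as $(\eps_n^2+|\la-\la_n|^2)^{\beta}$ with $\beta\in\R$ and $\liminf n\eps_n>0$. It is preserved under sums and under multiplication by densities of the second kind. Thus the number and the locations of the singularities are not restricted, and no uniform integrability is needed.

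\begin{assumption}[Contiguity]\label{ass:cont}
For every $a\in\cA$, there is $\delta>0$ such that $\P^a_{n,N}$ and $\P^0_{n,N}$ are mutually contiguous for $N=\lceil(1+\delta)n\rceil$.
\end{assumption}

With $\delta=0$, this would be the usual requirement that $a$ be a local alternative. Remark~\ref{rem:echo} shows that the margin $\delta>0$ cannot be dropped. The assumption is essentially a bound on the Whittle information. To see this, define for a signed measure $\eta$ on $\T$
\[
D_k(\eta)=\frac{|\eta|(I_k)}{\mu_n(I_k)},\qquad \|\eta\|_n=\Bigl(\sum_kD_k(\eta)^2\Bigr)^{1/2}.
\]

\begin{proposition}\label{prop:cont}
Let Assumption~\ref{ass:temp} hold and fix $a\in\cA$.
\begin{enumerate}
\item[(i)] Suppose that $\mu_n^a$ also satisfies Assumption~\ref{ass:temp}, that $\mu_n^a(I_k)\ge c\mu_n(I_k)$ for some $c>0$ and all $k$, and that $\|\mu_n^a-\mu_n\|_n=O(1)$. Then Assumption~\ref{ass:cont} holds for $a$, with any $\delta$.
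\item[(ii)] Suppose that Assumption~\ref{ass:cont} holds for $a$. Then $\max_k\mu_n^a(I_k)/\mu_n(I_k)=O(1)$. Moreover, there are signed measures $\eta_n^a$ with $\|\eta^a_n\|_n=O(1)$ that have the same Fourier coefficients as $\mu_n^a-\mu_n$ at all $t\in(-n,n)^d$.
\end{enumerate}
\end{proposition}

We now define the factors in \eqref{eq:product}. Let $\Gamma$ be a nonnegative definite kernel on $\cA$ with $\Gamma(0,0)=0$. The Gaussian shift experiment $\cG(\Gamma)$ has log-likelihood ratios $Z(a)-\frac12\Gamma(a,a)$, where $Z$ is a centered Gaussian process with covariance $\Gamma$.

A \emph{frequency} is a sequence $(\la_n)$ in $\T$ that is either a constant in $\{0,\pi\}^d$ or satisfies $n|2\la_n|\to\infty$. We call it \emph{real} in the first case and \emph{complex} in the second. Two frequencies are \emph{separated} if $n|\la_n\pm\la_n'|\to\infty$ for both signs. The \emph{local spectrum} at $(\la_n)$ is the family $\si=(\si^a)_{a\in\cA}$ of vague limits on $\R^d$,
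\begin{equation}\label{eq:local}
\si^a=\lim_{n\to\infty}\frac{\mu_n^a(\la_n+\cdot/n)}{m_n(\la_n)}.
\end{equation}
If $\cA$ is countable, these limits exist along subsequences by \eqref{eq:temp} and Proposition~\ref{prop:cont}(ii).

Let $\mathcal D$ be the real vector space of smooth functions with compact support in $(0,1)^d$. The functions are real-valued for a real frequency and complex-valued for a complex one. Put $\widehat\vp(\omega)=\int \vp(x)e^{i\omega\cdot x}dx$. In the experiment $\cC(\si)$, one observes a centered real Gaussian process $(Y(\vp))_{\vp\in\mathcal D}$ with
\begin{equation}\label{eq:cov}
\E^a[Y(\vp)Y(\vp')]=\operatorname{Re}\int_{\R^d}\widehat\vp\,\overline{\widehat{\vp'}}\,d\si^a.
\end{equation}
This is a real or a circularly symmetric complex stationary generalized process on $(0,1)^d$. For example, an AR(1) process with coefficient $1-c/n$ has local spectrum proportional to $(c^2+\omega^2)^{-1}d\omega$ at zero, and $Y$ is an Ornstein--Uhlenbeck process. For the corresponding MA(1) process, the local spectrum is proportional to $(c^2+\omega^2)\,d\omega$.

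Let $H(\si)$ be the completion of $\mathcal D$ for the inner product \eqref{eq:cov} with $a=0$, and let $I+A^a$ be the operator on $H(\si)$ that represents \eqref{eq:cov} for general $a$. Suppose that $A^a$ is Hilbert--Schmidt with eigenvalues $\varrho_i>-1$ and orthonormal eigenvectors $e_i$. By the Feldman--H\'ajek theorem, the log-likelihood ratio in $\cC(\si)$ is then
\begin{equation}\label{eq:Lambda}
\Lambda(A^a)=\frac12\sum_i\Bigl(\frac{\varrho_i}{1+\varrho_i}\,Y(e_i)^2-\log(1+\varrho_i)\Bigr).
\end{equation}

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] Let $\cA$ be countable and let Assumptions~\ref{ass:temp} and~\ref{ass:cont} hold. Every subsequence has a further subsequence along which the following holds. There are at most countably many pairwise separated frequencies $(\la_n^j)$, with local spectra $\si_j$, and a kernel $\Gamma$ such that the experiments converge to \eqref{eq:product}. More precisely, the operators $A_j^a$ of $\cC(\si_j)$ have eigenvalues above $-1$ and satisfy $\sum_j\|A_j^a\|_\HS^2<\infty$, and in the sense of finite-dimensional distributions under $\P_n^0$,
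\begin{equation}\label{eq:limit}
\ell_n(a)\stackrel{d}{\longrightarrow} Z(a)-\tfrac12\Gamma(a,a)+\sum_j\Lambda(A_j^a).
\end{equation}
The processes in this sum are independent, and the series converges in $L^2$.
\item[(ii)] Let $\cA$ be finite, and consider the arrays that satisfy Assumption~\ref{ass:temp} and the hypotheses of Proposition~\ref{prop:cont}(i) for all $a$. Their subsequential limits are exactly the experiments \eqref{eq:product} in which $\Gamma$ is arbitrary, at most $2^d$ factors are real (with symmetric $\si_j^a$), and
\begin{itemize}
\item all $\si_j^a$ satisfy \eqref{eq:temp} with common constants;
\item $\si_j^a(I_k)\ge c\,\si_j^0(I_k)$ for some $c>0$ and all $a,j,k$;
\item $\sum_j\sum_k\bigl(|\si_j^a-\si_j^0|(I_k)/\si_j^0(I_k)\bigr)^2<\infty$ for all $a$.
\end{itemize}
In these three conditions, we take $n=1$ and replace $\T$ by $\R^d$.
\end{enumerate}
\end{theorem}

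The next result says when the non-Gaussian factors are absent.

\begin{theorem}\label{thm:lindeberg}
Let $\cA$ be countable and let Assumptions~\ref{ass:temp} and~\ref{ass:cont} hold. All subsequential limits are Gaussian shift experiments if and only if, for all $a\in\cA$ and $\psi\in C_c^\infty((-1,1)^d)$,
\begin{equation}\label{eq:lindeberg}
\sup_{\la\in\T}\ \frac1{n^dm_n(\la)}\Bigl|\sum_{t\in\Z^d}\psi(t/n)\bigl(\gamma_n^a(t)-\gamma_n^0(t)\bigr)e^{-it\cdot\la}\Bigr|\to0.
\end{equation}
\end{theorem}

In words, the alternative must not change the mean of any lag-window spectral estimate with window length of order $n$ by a nonvanishing fraction of the local spectral level.

\begin{remark}\label{rem:echo}
Let $d=1$ and $\mu_n^a(d\la)=(1+2a\cos((n-1)\la))\,d\la/2\pi$ with $|a|<\frac12$. The sample is standard white noise, except that its first and last observations have correlation $a$. Hence $\P_n^a$ and $\P_n^0$ are mutually contiguous and the limit is not Gaussian. Yet \eqref{eq:lindeberg} holds and every factor $\cC(\si)$ is uninformative. Both theorems therefore fail if Assumption~\ref{ass:cont} is imposed with $\delta=0$.
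\end{remark}

To compute $\Gamma$, put $[h]_n=(\sum_k\sup_{I_k}h^2)^{1/2}$ for a real function $h$ on $\T$. We call $(h_n)$ \emph{slowly varying} if $[h_n]_n=O(1)$ and $[\operatorname{osc}h_n]_n\to0$, where $\operatorname{osc}h_n(\la)=\sup_{|\la'-\la|\le1/n}|h_n(\la')-h_n(\la)|$. Given frequencies $(\la_n^j)$, let $N_n(R)$ be the set of $k$ for which $I_k$ is within distance $R/n$ of some $\pm\la_n^j$ with $j\le R$.

\begin{theorem}\label{thm:whittle}
Let Assumptions~\ref{ass:temp} and~\ref{ass:cont} hold, and let $(\la_n^j)$ be pairwise separated frequencies with local spectra $\si_j$. Suppose that $\mu_n^a-\mu_n=h_n^a\mu_n+\zeta_n^a$, where $(h_n^a)$ is slowly varying, $\|\zeta_n^a\|_n=O(1)$ and
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\limsup_{n\to\infty}\sum_{k\notin N_n(R)}D_k(\zeta_n^a)^2=0.
\end{equation}
Then \eqref{eq:limit} holds along the full sequence, provided that the following limits exist:
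\begin{equation}\label{eq:whittle}
\Gamma(a,a')=\lim_{n\to\infty}\frac{n^d}{2(2\pi)^d}\int_\T h_n^a(\la)h_n^{a'}(\la)\,d\la.
\end{equation}
\end{theorem}

Finally, we turn to estimation. Let $\Theta\subset\R^M$ be compact, $\theta_0\in\Theta$ and $U_n=R_n^{-1}(\Theta-\theta_0)$. We index the model by $u\in U_n$. Let $\widehat u_n$ be any measurable maximizer of $\ell_n$ over $U_n$.

\begin{assumption}[Separation]\label{ass:mle}
There are $K,B,\beta>0$ and a closed set $U\subset\R^M$ with the following properties.
\begin{enumerate}
\item[(a)] The measures $\mu_n^u$, $u\in U_n$, satisfy Assumption~\ref{ass:temp} with common constants.
\item[(b)] If $u,u'\in U_n$ and $|u-u'|\le1$, then $\|\mu_n^{u'}-\mu_n^u\|_n\le K(1+|u|)^B|u-u'|$, where the norm is formed with $\mu_n^u$ in place of $\mu_n$.
\item[(c)] If $u\in U_n$ and $|u|\ge K$, there are $\eps\in(0,1)$ and a cube of side $2\pi L/n$ such that $L^d\eps^2\ge|u|^\beta/K$ and, on this cube, $\mu_n^u\ge(1+\eps)\mu_n^0$ or $\mu_n^0\ge(1+\eps)\mu_n^u$.
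\item[(d)] We have $U_n\subset U$, every bounded subset of $U$ is eventually contained in $U_n$, and the finite-dimensional distributions of $\ell_n$ converge to those of a process $\ell$ on $U$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:MLE}
Under Assumption~\ref{ass:mle}, there are $K',c>0$ such that $\P_n^0(|\widehat u_n|>r)\le K'e^{-cr^\beta}$ for all $r>0$ and all large $n$. The process $e^{\ell}$ has a continuous version that attains its maximum. If the maximizer $\widehat u$ is almost surely unique, then $\widehat u_n\to\widehat u$ in distribution, and all moments converge.
\end{theorem}

We make no claim about spectra that violate Assumption~\ref{ass:temp}. These include band-limited spectra and peaks that are much narrower than $1/n$ and dominate the adjacent cells.

\section{Applications}\label{sec:appl}

\subsection{Mat\'ern Fields under Infill Asymptotics}

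Let $d\le3$ and let $V$ be a centered stationary Gaussian field on $\R^d$ with spectral density
\[
b\,(\kappa^2+|\omega|^2)^{-\alpha},\qquad b,\kappa>0,\quad\alpha>d/2.
\]
Here $\alpha-d/2$ is the smoothness, $\kappa$ is the inverse range and $b$ is the microergodic parameter. We observe $X_t=V(t/n)+\varepsilon_t$ for $t\in\{0,\dots,n-1\}^d$, where the $\varepsilon_t$ are independent $\cN(0,(2\pi)^dv)$ errors, independent of $V$. We consider two models:
\begin{enumerate}
\item[(A)] $v=0$ and $\theta=(\log b,\alpha,\kappa)$. Put $\rho_n=n$, $\mathcal X=[-\pi,\pi]^d$, $p(x)=1$ and $F(x)=\partial_\alpha\log\sum_{j\in\Z^d}|x+2\pi j|^{-2\alpha}\big|_{\alpha=\alpha_0}$.
\item[(B)] $v>0$ and $\theta=(\log b,\alpha,\kappa,\log v)$. Put $\rho_n=n^{d/(2\alpha_0)}$, $\mathcal X=\R^d$, $p(x)=b_0/(b_0+v_0|x|^{2\alpha_0})$ and $F(x)=-2\log|x|$.
\end{enumerate}
In both models, $\Theta$ is a compact box of admissible values with $\theta_0$ in its interior, and the MLE is the global maximizer over $\Theta$. Define the positive definite matrix
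\[
I=\frac1{2(2\pi)^d}\int_{\mathcal X}p(x)^2\begin{pmatrix}1&F(x)\\F(x)&F(x)^2\end{pmatrix}dx.
\]

\begin{corollary}\label{cor:matern}
Under $\theta_0$,
\[
\rho_n^{d/2}\begin{pmatrix}\log(\widehat b_n/b_0)-2(\widehat\alpha_n-\alpha_0)\log\rho_n\\ \widehat\alpha_n-\alpha_0\end{pmatrix}\stackrel{d}{\longrightarrow}\cN(0,I^{-1}),\qquad \widehat\kappa_n\stackrel{d}{\longrightarrow}\widehat\kappa,
\]
and, in model (B), $n^{d/2}\log(\widehat v_n/v_0)\stackrel{d}{\longrightarrow}\cN(0,2)$. The convergence is joint, the limits are independent, and all moments converge. The variable $\widehat\kappa$ is the MLE of $\kappa$, over the same interval, when $V$ is observed without error on all of $(0,1)^d$ and $(b_0,\alpha_0)$ is known. It is almost surely unique and it is not constant.
\end{corollary}

The Gaussian limits have the inverse Fisher information of the LAN submodel with known $\kappa$ as their covariance. Thus estimating the range costs nothing asymptotically, although it cannot be done consistently. Conversely, neither the nugget nor the unknown smoothness affects the limit law of $\widehat\kappa_n$.

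\subsection{High-Frequency Sampling over an Arbitrary Horizon}

Let $V$ be the stationary solution of $dV_t=-\kappa V_t\,dt+\varsigma\,dB^H_t$, where $B^H$ is a fractional Brownian motion. We observe $X_t=V_{t\Delta_n}$ for $t=0,\dots,n-1$, where $\Delta_n\to0$ and $T_n=n\Delta_n\to T\in(0,\infty]$. The local parameters are defined by
\begin{equation}\label{eq:fOUpar}
H=H_0+\frac{a_1}{\sqrt n},\qquad \varsigma^2\Delta_n^{2H}=\varsigma_0^2\Delta_n^{2H_0}e^{a_2/\sqrt n},\qquad\kappa=\kappa_0+\frac{a_3}{\sqrt{T_n}},
\end{equation}
where $a_3>-\kappa_0\sqrt T$ if $T<\infty$. The middle relation plays the role of a nondiagonal rate matrix. With $C(H)=\Gamma(2H+1)\sin(\pi H)$, let $F(\la)$ be the derivative of $\log(C(H)\sum_{j\in\Z}|\la+2\pi j|^{-1-2H})$ with respect to $H$ at $H_0$.

\begin{corollary}\label{cor:fOU}
The experiments converge to the product of two factors. The first is the Gaussian shift in $(a_1,a_2)$ with information $\frac1{4\pi}\int_{-\pi}^\pi(F,1)^T(F,1)\,d\la$. If $T=\infty$, the second is the Gaussian shift in $a_3$ with information $1/(2\kappa_0)$. If $T<\infty$, it is the continuous observation of $V$ on $(0,T)$ with parameters $(\kappa_0+a_3/\sqrt T,H_0,\varsigma_0)$.
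\end{corollary}

For $T=\infty$, this gives LAN without the relation between $T_n$, $\Delta_n$ and $H$ imposed in Corollary~2 of \cite{CM25}.

\subsection{Autoregressions near a Unit Root}

Let $X$ be a stationary Gaussian AR(1) process with coefficient $1-\kappa\Delta_n$ and innovation variance $\varsigma^2\Delta_n$, where again $\Delta_n\to0$ and $n\Delta_n\to T\in(0,\infty]$.

\begin{corollary}\label{cor:AR}
With the local parameters \eqref{eq:fOUpar} for $H=H_0=\frac12$ and $a_1=0$, the conclusion of Corollary~\ref{cor:fOU} holds.
\end{corollary}

In particular, LAN holds for $\Delta_n=n^{-\alpha}$ with any $\alpha\in(0,1)$, whereas \cite{CM25} require $\alpha<\frac15$.

\appendix

\section{Proof of Corollaries~\ref{cor:matern}--\ref{cor:AR}}\label{app:cor}

Throughout the appendices, $K$ and $c$ are positive constants that do not depend on $n$ and may change from line to line. The following lemma reduces all three corollaries to pointwise estimates.

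\begin{lemma}\label{lem:verify}
Suppose that every $\mu_n^a$ satisfies Assumption~\ref{ass:temp} and has a density $f_n^a$ such that, for $\la\in[-\pi,\pi]^d\setminus I_0$,
\[
\log\frac{f_n^a(\la)}{f_n^0(\la)}=O\bigl((1+n|\la|)^{-\gamma}\bigr)+\sum_{i=1}^2r_{n,i}^{-d/2}\,\Psi^a_{n,i}\Bigl(\frac{n\la}{r_{n,i}}\Bigr).
\]
Here $\gamma>d/2$, $r_{n,1}=n$, $r_{n,2}\to\infty$ and $r_{n,2}/n\to0$, and either term of the sum may be absent. Suppose further that
\[
|\Psi^a_{n,i}(x)|\le K(1+|\log|x||)\min(1,|x|^{-d}),
\]
and that $\Psi^a_{n,i}$ converges locally uniformly to a continuous function $\Psi_i^a$ on $\T\setminus\{0\}$ for $i=1$ and on $\R^d\setminus\{0\}$ for $i=2$. Then, along any subsequence on which the local spectrum $\si$ at zero exists, the experiments converge to $\cG(\Gamma)\otimes\cC(\si)$ with
\[
\Gamma(a,a')=\frac1{2(2\pi)^d}\sum_{i=1}^2\int\Psi_i^a\Psi_i^{a'}\,dx.
\]
\end{lemma}

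\begin{proof}
The log-ratio is bounded outside $I_0$. Hence $\mu_n^a(I_k)\asymp\mu_n(I_k)$ for $k\ne0$, and for $k=0$ by temperedness. Denote the sum over $i$ by $S_n$ and set it to zero on $I_0$. The envelope of $\Psi^a_{n,i}$ is square integrable and varies by a bounded factor on each cell other than $I_0$. Thus $[S_n]_n=O(1)$ and $\sup|S_n|\to0$.

Define $h_n^a$ like $S_n$, but with $\chi_R\Psi_i^a$ in place of $\Psi^a_{n,i}$. Here $\chi_R$ is a continuous cutoff with values in $[0,1]$ that equals $1$ for $1/R\le|x|\le R$ and vanishes near $0$ and $\infty$. For fixed $R$, the sequence $h_n^a$ is slowly varying by uniform continuity, and its two terms are asymptotically orthogonal because $r_{n,2}/n\to0$. By the envelope, $\limsup_n[S_n-h_n^a]_n\to0$ as $R\to\infty$. If we let $R=R_n\to\infty$ slowly, then $h_n^a$ is slowly varying, $[S_n-h_n^a]_n\to0$, and \eqref{eq:whittle} gives the stated $\Gamma$.

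For $\zeta_n^a=\mu_n^a-\mu_n-h_n^a\mu_n$, we obtain $D_k(\zeta_n^a)\le K(1+|k|)^{-\gamma}+o_{n,k}$ with $\sum_ko_{n,k}^2\to0$. Now apply Proposition~\ref{prop:cont}(i) and Theorem~\ref{thm:whittle}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matern}]
Write $\rho=\rho_n$ and use the linear coordinates
\[
u_1=\rho^{d/2}\Bigl(\log\frac b{b_0}-2(\alpha-\alpha_0)\log\rho\Bigr),\quad u_2=\rho^{d/2}(\alpha-\alpha_0),\quad u_3=\kappa-\kappa_0,\quad u_4=n^{d/2}\log\frac v{v_0},
\]
omitting $u_4$ in model (A). The sets $U_n$ are convex and have diameter at most $n^K$. Let $U$ be the set of all $u$ for which $\kappa_0+u_3$ is in the range allowed by $\Theta$. For $\la\in[-\pi,\pi]^d$, put $x=n\la/\rho$, $y=\rho^{-1}+|x|$ and $z=\rho^{-d/2}u_1$. Up to a factor that does not depend on $u$ or $\la$, the aliasing formula gives the spectral density
\[
f^u=b_0e^zG+v,\qquad G=\sum_{j\in\Z^d}\bigl(\kappa^2\rho^{-2}+|x+2\pi jn/\rho|^2\bigr)^{-\alpha}.
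\]
Termwise differentiation shows that, uniformly on $\Theta$,
\begin{equation}\label{eq:G}
G\asymp y^{-2\alpha},\qquad|\partial_\alpha\log G|\le K(1+|\log y|),\qquad|\partial_\kappa\log G|\le K(\rho y)^{-2}.
\end{equation}
Since $\rho y=1+n|\la|$, Assumption~\ref{ass:mle}(a) follows.

\emph{Condition (b).} Let $p^u=b_0e^zG/f^u$. Then $p^u\le Ke^{z_+}\min(1,y^{-d})$, and the derivatives of $\log f^u$ with respect to $u_1,\dots,u_4$ are
\begin{equation}\label{eq:scores}
\rho^{-d/2}p^u,\qquad\rho^{-d/2}p^u\,\partial_\alpha\log G,\qquad p^u\,\partial_\kappa\log G,\qquad n^{-d/2}(1-p^u).
\end{equation}
By \eqref{eq:G}, these functions are uniformly bounded and their norms $[\cdot]_n$ are at most $Ke^{z_+}$. For the third one, this uses $d\le3$. We always have $z\le K\log n$, and $z\ge1$ forces $|u|\ge\rho^{d/2}$. Hence $e^{z_+}\le K(1+|u|)^B$, and (b) follows by integrating along a segment.

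\emph{Condition (d).} Fix $u$, and integrate \eqref{eq:scores} from $0$ to $u$, changing $u_3$ last. The change of $u_3$ contributes $O((1+n|\la|)^{-2})$. The rest has the form required in Lemma~\ref{lem:verify}. In model (A), $\Psi_1=u_1+u_2F$. In model (B), $r_{n,2}=\rho$, $\Psi_1=u_4$ and $\Psi_2=p\,(u_1+u_2F)$.

At $\la=\omega/n$, we have $G=\rho^{2\alpha}((\kappa^2+|\omega|^2)^{-\alpha}+o(1))$. Moreover, $z\to0$, $\rho^{2(\alpha-\alpha_0)}\to1$ and $v=o(\rho^{2\alpha})$. The local spectrum at zero is therefore $(\kappa^2+|\omega|^2)^{-\alpha_0}d\omega$, up to a constant that does not depend on $u$. Thus $\ell(u)$ is the sum of independent log-likelihood ratios: a Gaussian shift in $(u_1,u_2)$ with information $I$, a Gaussian shift in $u_4$ with information $\frac12$, and $\Lambda(A^\kappa)$ from the continuous observation of $V$.

\emph{Condition (c).} Let $|u|$ be large and put $\Delta=|z|+|\alpha-\alpha_0|\asymp\rho^{-d/2}|(u_1,u_2)|$. Note that $\rho^{-2}=o(\Delta)$ whenever $|(u_1,u_2)|\ge1$. Since $|u|\le n^K$, it suffices to find a cube with $L^d\eps^2\ge c\min(\rho^d,|u|^2)$.

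In model (A), let $g_\alpha(x)=\log\sum_j|x+2\pi j|^{-2\alpha}$. Away from the origin,
\[
\log(f^u/f^0)=z+g_\alpha-g_{\alpha_0}+O(\rho^{-2}).
\]
The derivative $\partial_\alpha g_\alpha(x)$ is a weighted average of the numbers $-2\log|x+2\pi j|$. For all admissible $\alpha$, it is at most $-2\log\pi$ at $(\pi,\dots,\pi)$ and positive at a fixed point close to the origin. Hence $|z+g_\alpha-g_{\alpha_0}|\ge c\Delta$ at one of these two points. The gradient of this function is $O(\Delta)$ near both points, so the bound persists with a constant sign on a cube of fixed size. This gives $L\asymp n$ and $\eps\asymp\min(1,\Delta)$.

In model (B), choose a cube of fixed size in the variable $x$, close to but away from the origin, on which $f^0\ge4\max_\Theta v$. If $|z|$ exceeds a large constant $z_0$, then $f^u\ge2f^0$ or $f^0\ge2f^u$ on this cube, so we can take $L\asymp\rho$ and $\eps=\frac12$. Now let $|z|\le z_0$.

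If $|u_4|\le|(u_1,u_2)|$, we work on the annulus $1\le|x|\le2$. There $f^u\asymp f^0\asymp1$ and
\[
f^u-f^0=b_0\bigl(e^z|x|^{-2\alpha}-|x|^{-2\alpha_0}\bigr)+v-v_0+o(\Delta).
\]
The error term accounts for $\kappa$, which contributes $O(\rho^{-2})$, and for the terms $j\neq0$ of $G$, which contribute $O(\Delta(\rho/n)^d\log n)$. The map that sends $(z,\alpha)$ to the function $e^z|x|^{-2\alpha}$ modulo constants is injective and has an injective derivative. By compactness, the bracket has oscillation at least $c\Delta$ on the annulus. Its gradient is $O(\Delta)$. We therefore find a cube with $L\asymp\rho$ and $\eps\asymp\Delta$.

If $|u_4|>|(u_1,u_2)|$, take a fixed cube in the variable $\la$ away from the origin. There $f^u\asymp f^0\asymp1$ and
\[
f^u-f^0=v-v_0+O\bigl(\Delta(\rho/n)^d\log n+n^{-2}\bigr)=(v-v_0)(1+o(1)),
\]
because $\Delta\le K\rho^{-d/2}|u_4|$ and $|v-v_0|\asymp n^{-d/2}|u_4|$. This gives $L\asymp n$ and $\eps\asymp n^{-d/2}|u_4|$, and completes the proof of (c).

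\emph{Uniqueness.} The Gaussian terms of $\ell$ have unique maximizers with the stated laws. The map $\kappa\mapsto A^\kappa$ is Lipschitz in the Hilbert--Schmidt norm. Indeed, $A^\kappa-A^{\kappa'}$ is the entrywise limit of compressions of operators whose norms are at most $K|\kappa-\kappa'|$, by (b), Lemma~\ref{lem:bounds} and Step~1 in the proof of Lemma~\ref{lem:split}. For $\kappa\ne\kappa'$, the two local spectra are strictly ordered. The quadratic form of $A^\kappa-A^{\kappa'}$ is thus definite on $\mathcal D$, and this operator has infinite rank. By Lemma~\ref{lem:unique}, $\widehat\kappa$ is unique, and Theorem~\ref{thm:MLE} applies. If $\widehat\kappa$ were constant, one likelihood would dominate all others almost surely. They all have mean one, so they would coincide, which is false.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:fOU} and~\ref{cor:AR}]
The spectral density in Corollary~\ref{cor:fOU} is $\varsigma^2\Delta_n^{2H}C(H)(g_0+g_1)/2\pi$, where
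\[
g_0(\la)=\frac{|\la|^{1-2H}}{\kappa^2\Delta_n^2+\la^2},\qquad g_1(\la)=\sum_{j\ne0}g_0(\la+2\pi j)\asymp1.
\]
It satisfies Assumption~\ref{ass:temp} because $n\Delta_n$ is bounded below. The $H$-derivative of $\log(C(H)(g_0+g_1))$ is $O(1+|\log|\la||)$ and converges to $F$ locally uniformly off the origin. The change of $(H,\varsigma)$ therefore contributes $\Psi_1=a_1F+a_2$ in Lemma~\ref{lem:verify}. With $x=\la/\Delta_n$,
\[
\partial_\kappa\log(g_0+g_1)=-\frac{2\kappa}{\kappa^2+x^2}\,\frac{g_0}{g_0+g_1}+O(\Delta_n^2),
\]
and $g_0/(g_0+g_1)\to1$ locally uniformly in $x\ne0$.

If $T<\infty$, the change of $\kappa$ contributes $O((1+n|\la|)^{-1})$. The local spectrum at zero is proportional to $|\omega|^{1-2H_0}(\kappa^2T^2+\omega^2)^{-1}d\omega$, which is the spectrum of $V_{T\cdot}$.

If $T=\infty$, the change of $\kappa$ contributes $\Psi_2(x)=-2a_3\kappa_0/(\kappa_0^2+x^2)$ with $r_{n,2}=T_n$, and $\frac1{4\pi}\int\Psi_2^2=a_3^2/(2\kappa_0)$. The magnified densities in \eqref{eq:local} are bounded by $K(1+|\omega|^{1-2H})$ near zero, and their ratios tend to $1$ for $\omega\neq0$. Hence no subsequential local spectrum at zero depends on $a$, and the factor $\cC(\si)$ is uninformative.

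In Corollary~\ref{cor:AR}, the spectral density is $\frac{\varsigma^2\Delta_n}{2\pi}(\kappa^2\Delta_n^2+(1-\kappa\Delta_n)|1-e^{i\la}|^2)^{-1}$. Its logarithmic $\kappa$-derivative is $O((1+x^2)^{-1}+\Delta_n)=O((1+|x|)^{-1})$ and converges locally uniformly to $-2\kappa/(\kappa^2+x^2)$. The same argument applies.
\end{proof}

\section{Technical Tools}\label{app:tools}

\subsection{Polynomials with Tempered Weights}

Assumption~\ref{ass:temp} is in force in this subsection, and the constants depend on $\mu_n$ only through \eqref{eq:temp}. Let $\cP_N$ be the span of the functions $e^{it\cdot\la}$, $t\in\{0,\dots,N-1\}^d$, with the inner product of $L^2(\mu_n)$. We assume $N\le Bn$ for a fixed $B$. For a signed measure $\eta$, define the Hermitian operator $A_N(\eta)$ on $\cP_N$ by
\[
\langle A_N(\eta)p,q\rangle=\int p\bar q\,d\eta.
\]
Let $H_n$ be the real space of polynomials in $\cP_n$ with real coefficients $p_t$. The operator $A_n^a=A_n(\mu_n^a-\mu_n)$ preserves $H_n$ and has the same eigenvalues on $H_n$ as on $\cP_n$. The process $p\mapsto\sum_tp_tX_t$ on $H_n$ is standard Gaussian under $\P_n^0$ and has covariance $I+A_n^a$ under $\P_n^a$. Hence $\ell_n(a)=\Lambda(A_n^a)$.

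For $\vp\in C_c^\infty(\R^d)$ and every $M$, Poisson summation gives
\begin{equation}\label{eq:poisson}
n^{-d}\sum_{t}\vp(t/n)e^{it\cdot\la}=\sum_{j\in\Z^d}\widehat\vp\bigl(n(\la+2\pi j)\bigr)=O\bigl((1+n|\la|)^{-M}\bigr).
\end{equation}
For $\eps\in(0,1)$, let $\Phi_\eps$ be such a polynomial with $\vp\ge0$ supported in $(0,\eps)^d$, normalized by $\Phi_\eps(0)=1$. Since $M$ is arbitrary, \eqref{eq:poisson} absorbs the factor from \eqref{eq:temp} that arises when the weight $m_n^{1/2}$ is moved from one point to another. What remains is a convolution with $(1+|k|)^{-d-1}$, which is bounded on $\ell^2$ by Young's inequality. We use this argument repeatedly. Put
\[
x_k(p)=\mu_n(I_k)^{1/2}\sup_{I_k}|p|.
\]

The first lemma is a sampling inequality of the kind proved for doubling weights by \cite{MT00}. The division into good and bad cells follows \cite{K01}.

\begin{lemma}\label{lem:sampling}
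For $p\in\cP_N$, we have $\sum_kx_k(p)^2+n^{-2}\sum_kx_k(\nabla p)^2\le K\|p\|^2$.
\end{lemma}

\begin{proof}
Take $\vp=1$ on $[0,B]^d$. Then $p$ equals its convolution with $(2\pi)^{-d}\sum_t\vp(t/n)e^{it\cdot\la}$. The gradient of this kernel is $O(n^{d+1}(1+n|\la|)^{-M})$, so Young's inequality gives $\sum_kx_k(\nabla p)^2\le K_0^2n^2\sum_kx_k(p)^2$.

Call $k$ good if $x_k(\nabla p)\le2K_0nx_k(p)$. The other cells carry at most a quarter of $\sum_kx_k(p)^2$. A good cell contains a cube of side $\delta/n$ on which $|p|\ge\frac12\sup_{I_k}|p|$, where $\delta$ depends only on $K_0$ and $d$. Thus $\int_{I_k}|p|^2d\mu_n\ge\underline c(\delta)x_k(p)^2/4$. Summing over the good cells proves the claim.
\end{proof}

The next bounds are analogous to those of \cite{L87} for Toeplitz operators on Bergman spaces. We write $\|\cdot\|_1$ for the trace norm.

\begin{lemma}\label{lem:bounds}
For $A=A_N(\eta)$ and $D_k=D_k(\eta)$,
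\[
\|Ap\|^2\le K\sum_kD_k^2x_k(p)^2,\qquad\|A\|_1\le K\sum_kD_k,\qquad\|A\|_\HS\le K\|\eta\|_n.
\]
In particular, $\|A\|_\op\le K\max_kD_k$.
\end{lemma}

\begin{proof}
The first bound and the last claim follow from $|\langle Ap,q\rangle|\le\sum_kD_kx_k(p)x_k(q)$ and Lemma~\ref{lem:sampling}. Let $\mathcal K$ be the reproducing kernel of $\cP_N$. By Lemma~\ref{lem:sampling}, $\mathcal K(\la,\la)=\sup_{\|p\|=1}|p(\la)|^2\le K/\mu_n(I_k)$ on $I_k$. Hence $\|A\|_1\le\int\mathcal K(\la,\la)\,d|\eta|\le K\sum_kD_k$.

Write $|\eta|=D_k\tilde\eta$ on $I_k$ with $\tilde\eta(I_k)\le\mu_n(I_k)$. Then
\[
\|A\|_\HS^2=\iint|\mathcal K|^2\,d\eta\,d\eta\le\sum_{k,l}D_kD_l\,w_{kl},\qquad w_{kl}=\int_{I_k}\int_{I_l}|\mathcal K|^2\,d\tilde\eta\,d\tilde\eta.
\]
Lemma~\ref{lem:sampling}, applied to $\mathcal K(\cdot,\la)$, gives $\sum_lw_{kl}\le K\int_{I_k}\mathcal K(\la,\la)\,d\tilde\eta\le K$. As $w$ is symmetric, the bound $2D_kD_l\le D_k^2+D_l^2$ finishes the proof.
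\end{proof}

The third lemma adapts the dimension count of \cite{L67} to tempered weights.

\begin{lemma}\label{lem:landau}
Let $W\subset\T$ be a cube of side $2\pi L/n$ with $1\le L\le n$. Let $C_W=A_n(\mathbf 1_W\mu_n)$ and $\eps\in(0,\frac14)$.
\begin{enumerate}
\item[(i)] There is a subspace of $\cP_n$ of dimension at least $((1-3\eps)L-2)_+^d$ on which $\int_{W^c}|p|^2d\mu_n\le K_\eps L^{-d}\|p\|^2$.
\item[(ii)] We have $\tr C_W\le((1+4\eps)L+3)^d+K_\eps$.
\end{enumerate}
Consequently, $L^{-d}\tr C_W\to1$ and $L^{-d}\tr C_W^2\to1$ as $L\to\infty$, uniformly in $n$ and $W$.
\end{lemma}

\begin{proof}
(i) Let $N=\lfloor(1-\eps)n\rfloor$ and $\omega_j=2\pi j/N$. The polynomial
\[
P(\la)=\Phi_\eps(\la)N^{-d}\sum_{t\in\{0,\dots,N-1\}^d}e^{it\cdot\la}
\]
belongs to $\cP_n$, decays as in \eqref{eq:poisson}, and satisfies $P(\omega_j)=\mathbf 1_{\{j=0\}}$. Consider the span of the $P(\cdot-\omega_j)$ with $\omega_j$ at distance at least $2\pi\eps L/n$ from $W^c$. It has the required dimension. Its elements satisfy $p=\sum_jp(\omega_j)P(\cdot-\omega_j)$, where the sum runs over these $j$. Hence, for $\la\notin W$,
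\begin{equation}\label{eq:far}
m_n(\la)^{1/2}|p(\la)|\le K_\eps L^{-d}\sum_j(1+n|\la-\omega_j|)^{-d-1}m_n(\omega_j)^{1/2}|p(\omega_j)|.
\end{equation}
Young's inequality and Lemma~\ref{lem:sampling} give (i).

(ii) Now let $N=\lceil(1+\eps)n\rceil$ and $\omega_j=2\pi j/N$. For $p\in\cP_n$ and fixed $\la$, the product $p(\cdot)\Phi_\eps(\cdot-\la)$ belongs to $\cP_N$. The Lagrange polynomials of the grid are bounded by $1$, so $|p(\la)|\le\sum_j|p(\omega_j)\Phi_\eps(\omega_j-\la)|$.

Consider the $p$ that vanish at all $\omega_j$ within distance $2\pi\eps L/n$ of $W$. They form a subspace of codimension at most $((1+4\eps)L+3)^d$ and satisfy \eqref{eq:far} for $\la\in W$. The reproducing kernel of this subspace is therefore at most $K_\eps L^{-2d}/m_n(\la)$ on the diagonal of $W$. So the subspace contributes at most $K_\eps$ to $\tr C_W$. Its orthogonal complement contributes at most its dimension, because $0\le C_W\le I$.

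Finally, (i) and the min-max principle show that $C_W$ has at least $((1-3\eps)L-2)_+^d$ eigenvalues above $1-K_\eps L^{-d}$. Together with (ii) and $\tr C_W^2\le\tr C_W$, this proves the last claim.
\end{proof}

\subsection{Gaussian Likelihood Ratios}

Let $\xi$ be a standard Gaussian process on a real Hilbert space. For a symmetric Hilbert--Schmidt operator $A$ with $I+A\ge cI$, formula \eqref{eq:Lambda} can be written as
\begin{equation}\label{eq:LambdaB}
\Lambda(A)=\tfrac12Q(B)+\tfrac12\tr\psi(A),\qquad B=I-(I+A)^{-1},\qquad\psi(x)=\frac x{1+x}-\log(1+x).
\end{equation}
Here $Q(B)$ is the centered quadratic form $\langle B\xi,\xi\rangle-\tr B$, understood as an $L^2$-limit. It is linear in $B$, and $\|Q(B)\|_{L^m}\le K_m\|B\|_\HS$ for every $m$. Clearly, $\Lambda(A\oplus A')=\Lambda(A)+\Lambda(A')$ with independent summands. The Hellinger affinity of the two laws is
\begin{equation}\label{eq:affinity}
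\E\,e^{\Lambda(A)/2}=\prod_i\cosh\bigl(\tfrac12\log(1+\varrho_i)\bigr)^{-1/2}.
\end{equation}
The following facts are standard.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item[(i)] On the set where $I+A\ge cI$ and $\|A\|_\HS\le K$, the map $A\mapsto\Lambda(A)$ is Lipschitz from the Hilbert--Schmidt norm to $L^m$, for every $m$.
\item[(ii)] The laws $\cN(0,I)$ and $\cN(0,I+A_n)$ are mutually contiguous if and only if $A_n$ eventually lies in such a set.
\item[(iii)] If $\|A_n^a\|_\op\to0$ and $\frac12\tr(A_n^aA_n^{a'})\to\Gamma(a,a')$, then $\Lambda(A_n^a)\to Z(a)-\frac12\Gamma(a,a)$ in finite-dimensional distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $B-B'=(I+A)^{-1}(A-A')(I+A')^{-1}$ and $|\psi'(x)|\le K|x|$. For (ii), contiguity keeps \eqref{eq:affinity} away from zero, which bounds $\sum_i\log^2(1+\varrho_i)$. Conversely, if this sum is bounded, then (i) shows that the log-likelihood ratio is tight under both laws. For (iii), note that $\|B_n^a-A_n^a\|_\HS\to0$ and $\tr\psi(A_n^a)=-\frac12\|A_n^a\|^2_\HS+o(1)$. Then diagonalize any linear combination of the $A_n^a$ and apply Lyapunov's theorem.
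\end{proof}

The last lemma is in the spirit of \cite{C20}.

\begin{lemma}\label{lem:unique}
Let $\kappa\mapsto A^\kappa$ be Lipschitz in the Hilbert--Schmidt norm on a compact interval, with $I+A^\kappa\ge cI$. If $A^\kappa-A^{\kappa'}$ has infinite rank for all $\kappa\ne\kappa'$, then the continuous version of $\Lambda(A^\kappa)$ has a unique maximizer almost surely.
\end{lemma}

\begin{proof}
Fix an orthonormal basis $(e_i)$ and put $\xi_i=\xi(e_i)$ and $G_i(\kappa)=\xi(B^\kappa e_i)$. By Lemma~\ref{lem:gauss}(i) and Kolmogorov's criterion, these processes and $\Lambda(A^\kappa)$ have versions that are H\"older continuous of order $\frac12$.

For fixed $i$, the variable $\Lambda(A^\kappa)$ is a quadratic polynomial in $\xi_i$ with derivative $G_i(\kappa)$. Its coefficients are continuous in $\kappa$ and independent of $\xi_i$. Given the coefficients, the maximum over $\kappa$ is a locally Lipschitz function of $\xi_i$, so it is almost surely differentiable at $\xi_i$. At such a point, its derivative equals $G_i(\kappa)$ for every maximizer $\kappa$. Hence any two maximizers satisfy $G_i(\kappa)=G_i(\kappa')$ for all $i$.

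For $\kappa\ne\kappa'$, the operator $B^\kappa-B^{\kappa'}$ has infinite rank. So there are five indices $i$ for which the Gaussian vector $(G_i(\kappa)-G_i(\kappa'))_i$ has a bounded density, uniformly in a neighborhood of the given pair. Cover this neighborhood by $O(\delta^{-2})$ squares of side $\delta$. If the H\"older constants are at most $R$, a zero in a square forces the vector to be $O(R\delta^{1/2})$ at its center. The probability that this happens in some square is $O(R^5\delta^{5/2-2})$. Let $\delta\to0$ and then $R\to\infty$. There is almost surely no zero in the neighborhood, and countably many neighborhoods cover all pairs.
\end{proof}

\section{Proofs}\label{app:proofs}

\subsection{Proof of Proposition~\ref{prop:cont}}

(i) Lemma~\ref{lem:bounds} bounds $\|A_N(\mu_n^a-\mu_n)\|_\HS$. The same lemma, with the roles of $\mu_n$ and $\mu_n^a$ exchanged, gives $\int|p|^2d\mu_n\le K\int|p|^2d\mu_n^a$ on $\cP_N$. Now apply Lemma~\ref{lem:gauss}(ii).

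(ii) We may assume $\delta<1$. By Lemma~\ref{lem:gauss}(ii), the operator $A=A_N(\mu_n^a-\mu_n)$ has bounded Hilbert--Schmidt norm. Let $\Phi=\Phi_{\delta/4}$. We have $|\Phi(\la)|\ge\frac12$ for $|\la|\le c/n$, and
\[
\int|\Phi(\la-x)|^2d\mu_n^a(\la)\le K\int|\Phi(\la-x)|^2d\mu_n(\la)\le Km_n(x).
\]
Covering a cell by boundedly many balls of radius $c/n$ proves the first claim.

For the second claim, let $S=\lceil(1+\delta/4)n\rceil$ and define $\eta_n^a=g(x)\,dx$, where
\[
g(x)=(2\pi)^{-d}\sum_{r\in\{-S,\dots,S\}^d}\int|\Phi(\la-x)|^2e^{ir\cdot(\la-x)}\,d(\mu_n^a-\mu_n)(\la).
\]
The Fourier coefficients of $|\Phi|^2$ sum to $1$ and are supported in $(-\delta n/4,\delta n/4)^d$. The real kernel $|\Phi(\la)|^2\sum_re^{ir\cdot\la}$ therefore has coefficient $1$ at every $t\in(-n,n)^d$. So $\eta_n^a$ has the required Fourier coefficients.

Write $r=r_+-r_-$ with coordinatewise positive and negative parts. Choose any points $y_k\in I_k$ and put
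\[
v_k^\pm(\la)=\mu_n(I_k)^{-1/2}e^{ir_\pm\cdot(\la-y_k)}\Phi(\la-y_k).
\]
These polynomials belong to $\cP_N$, since $S+\delta n/4<N$ for large $n$. By \eqref{eq:poisson} and Young's inequality, $\|\sum_kc_kv_k^\pm\|^2\le K\sum_k|c_k|^2$. Hence
\[
\sum_k|\langle Av_k^+,v_k^-\rangle|^2\le K\|A\|_\HS^2.
\]
The $r$th integral in $g(y_k)$ equals $\mu_n(I_k)\langle Av_k^+,v_k^-\rangle$, and there are $O(n^d)$ values of $r$. Minkowski's inequality gives $\sum_kg(y_k)^2/\mu_n(I_k)^2\le Kn^{2d}$. The points $y_k$ were arbitrary and each cell has volume $(2\pi/n)^d$, so $\|\eta_n^a\|_n\le K$. \qed

\subsection{A Splitting Lemma}

\begin{lemma}\label{lem:split}
Let $\cA$ be countable and let Assumptions~\ref{ass:temp} and~\ref{ass:cont} hold. Let $(\la_n^j)$ be pairwise separated frequencies with local spectra $\si_j$. Suppose that $A_n^a=A_n(\eta_n^a)$ with $\|\eta_n^a\|_n=O(1)$ and
\begin{equation}\label{eq:exhaust}
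\lim_{R\to\infty}\limsup_{n\to\infty}\max_{k\notin N_n(R)}D_k(\eta_n^a)=0.
\end{equation}
Then $A^a=\bigoplus_jA_j^a$ is a Hilbert--Schmidt operator on $H=\bigoplus_jH(\si_j)$ with $I+A^a\ge c_aI$. Moreover, there are orthogonal decompositions $H_n=H_n'\oplus H_n''$ and isometric embeddings of $H_n'$ into $H$, not depending on $a$, for which the compressions $\dot A_n^a$ and $\ddot A_n^a$ of $A_n^a$ to $H_n'$ and $H_n''$ satisfy
\begin{equation}\label{eq:split}
\|A_n^a-\dot A_n^a\oplus\ddot A_n^a\|_\HS\to0,\qquad\|\dot A_n^a-A^a\|_\HS\to0,\qquad\|\ddot A_n^a\|_\op\to0.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gauss}(ii), $\|A_n^a\|_\HS\le K$ and $I+A_n^a\ge c_aI$.

\emph{Step 1: Test functions.} For a sequence $(\la_n)$ with local spectrum $\si$ and for $\vp\in C_c^\infty((0,1)^d)$, let
\[
p_n^\vp(\la)=m_n(\la_n)^{-1/2}n^{-d}\sum_t\vp(t/n)e^{it\cdot(\la-\la_n)}\in\cP_n.
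\]
By \eqref{eq:poisson}, $m_n(\la_n)^{1/2}p_n^\vp(\la_n+\omega/n)\to\widehat\vp(\omega)$ locally uniformly, and $x_k(p_n^\vp)\le K(1+n|2\pi k/n-\la_n|)^{-M}$. Since $\mu_n^a(I_k)\le K\mu_n(I_k)$, it follows that
\begin{equation}\label{eq:gram}
\int p_n^\vp\,\overline{p_n^{\vp'}}\,d\mu_n^a\to\int\widehat\vp\,\overline{\widehat{\vp'}}\,d\si^a.
\end{equation}
The corresponding integral tends to zero if the two polynomials are centered at points whose distance, multiplied by $n$, diverges.

For a real frequency and real $\vp$, put $q_n^\vp=p_n^\vp$. For a complex frequency, put $q_n^\vp(\la)=(p_n^\vp(\la)+\overline{p_n^\vp(-\la)})/\sqrt2$. In both cases, $q_n^\vp\in H_n$. The inner products of the $q_n^\vp$ in $L^2(\mu_n^a)$ converge to \eqref{eq:cov}, and to zero between separated frequencies.

Choose an orthonormal basis $(e_i)$ of $H$ in which each element is a test function for one frequency. The vectors $q_n^{e_i}$ are asymptotically orthonormal. Gram--Schmidt turns them into orthonormal vectors $e_{n,i}$, defined for large $n$, with $\|e_{n,i}-q_n^{e_i}\|\to0$. Thus
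\begin{equation}\label{eq:entries}
\langle A_n^ae_{n,i},e_{n,l}\rangle\to\langle A^ae_i,e_l\rangle.
\end{equation}
The bounds on $A_n^a$ pass to $A^a$, by Fatou's lemma in the case of the Hilbert--Schmidt norm.

\emph{Step 2: Test functions exhaust each frequency.} Let $p_n\in H_n$ be unit vectors, defined along a subsequence, with $\langle p_n,e_{n,i}\rangle\to0$ for every $i$. Fix $j$, and write $\la_n=\la_n^j$ and $\si=\si_j^0$. We claim that
\[
F_n(\omega)=m_n(\la_n)^{1/2}p_n(\la_n+\omega/n)\to0\quad\text{locally uniformly}.
\]
By Lemma~\ref{lem:sampling} and \eqref{eq:temp}, $|F_n|+|\nabla F_n|\le K(1+|\omega|)^{s/2}$. So it suffices to show that any locally uniform limit point $F$ vanishes. Each $F_n$ is the Fourier transform of a measure on $[0,1]^d$, and the convergence holds in the sense of tempered distributions. Hence $F=\widehat\nu$ for a distribution $\nu$ supported in $[0,1]^d$.

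Let $Q_k=2\pi k+[-\pi,\pi]^d$ and $w_k=\si(Q_k)$. By \eqref{eq:temp}, $w_k$ is comparable to both the lower and the upper limit of $m_n(\la_n+2\pi k/n)/m_n(\la_n)$, uniformly in $k$. Thus $w_k\le K(1+|k-l|)^sw_l$, and Lemma~\ref{lem:sampling} and Fatou's lemma give
\[
\|F\|_*^2:=\sum_{k\in\Z^d}w_k\sup_{Q_k}|F|^2<\infty.
\]
This norm dominates the norm of $L^2(\si)$.

As in \eqref{eq:gram}, $\langle p_n,p_n^\vp\rangle\to\int F\,\overline{\widehat\vp}\,d\si$. For a real frequency and real $\vp$, the left side equals $\langle p_n,q_n^\vp\rangle$. For a complex frequency, $\langle p_n,q_n^\vp\rangle=\sqrt2\operatorname{Re}\langle p_n,p_n^\vp\rangle$. The $e_i$ are total in $H$, so in both cases $F$ is orthogonal in $L^2(\si)$ to $\widehat\vp$ for every complex $\vp\in C_c^\infty((0,1)^d)$.

We now show that $F$ lies in the closure of these functions. Choose $\chi_\iota\in C_c^\infty(\R^d)$, $\iota\in\{-1,1\}^d$, that sum to $1$ near $[0,1]^d$. We require that $x_i<\frac23$ on the support of $\chi_\iota$ if $\iota_i=1$, and $x_i>\frac13$ if $\iota_i=-1$. The Fourier transform $F_\iota$ of $\chi_\iota\nu$ is the convolution of $F$ with a Schwartz function. Young's inequality gives $\|F_\iota\|_*<\infty$.

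Convolve $\chi_\iota\nu$ with a smooth probability density that has compact support in $\{x:0<\iota_ix_i<\eps\text{ for all }i\}$, where $\eps<\frac13$. This moves the support into the open cube, so the result lies in $C_c^\infty((0,1)^d)$. Its Fourier transform is $F_\iota$ times a function that is bounded by $1$ and tends to $1$ pointwise as $\eps\to0$. It therefore converges to $F_\iota$ in $L^2(\si)$. Hence $F=\sum_\iota F_\iota$ lies in the closure, and $F=0$ in $L^2(\si)$. By \eqref{eq:temp}, $\si$ has full support. As $F$ is continuous, it vanishes everywhere.

\emph{Step 3: The remainder is small in operator norm.} Let $\Pi_{n,m}$ and $\Pi_m$ be the projections onto the spans of $e_{n,1},\dots,e_{n,m}$ and of $e_1,\dots,e_m$. We claim that
\begin{equation}\label{eq:op}
\lim_{m\to\infty}\limsup_{n\to\infty}\|A_n^a(I-\Pi_{n,m})\|_\op=0.
\end{equation}
If not, there is a subsequence of unit vectors $p_n$ as in Step~2 with $\|A_n^ap_n\|\ge\eps>0$. Since $|p_n(-\la)|=|p_n(\la)|$, Step~2 gives $\sum_{k\in N_n(R)}x_k(p_n)^2\to0$ for every $R$. Lemmas~\ref{lem:sampling} and~\ref{lem:bounds} then yield
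\[
\|A_n^ap_n\|\le o(1)+K\max_{k\notin N_n(R)}D_k(\eta_n^a).
\]
By \eqref{eq:exhaust}, this is a contradiction for large $R$.

\emph{Step 4: Conclusion.} For $m'>m$, the operator $(I-\Pi_{n,m'})A_n^a\Pi_{n,m}$ has rank at most $m$. Its Hilbert--Schmidt norm is therefore at most $\sqrt m\,\|A_n^a(I-\Pi_{n,m'})\|_\op$. Use \eqref{eq:entries} and \eqref{eq:op}, letting $n\to\infty$ and then $m'\to\infty$. This gives
\[
\lim_{n\to\infty}\|(I-\Pi_{n,m})A_n^a\Pi_{n,m}\|_\HS=\|(I-\Pi_m)A^a\Pi_m\|_\HS,
\]
and the right side tends to zero as $m\to\infty$. Let $H_n'$ be the range of $\Pi_{n,m_n}$, embedded by $e_{n,i}\mapsto e_i$. If $m_n\to\infty$ slowly enough, the last display, \eqref{eq:entries} and \eqref{eq:op} give \eqref{eq:split} for all of the countably many $a$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}--\ref{thm:whittle}}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
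Take $\eta_n^a$ from Proposition~\ref{prop:cont}(ii), so that $A_n^a=A_n(\eta_n^a)$. Enumerate $\cA=\{a_1,a_2,\dots\}$ and put
\[
d_{n,k}=\sum_i2^{-i}\frac{D_k(\eta_n^{a_i})}{1+\|\eta_n^{a_i}\|_n},
\]
where a term is read as zero for the finitely many $n$ at which $\eta_n^{a_i}$ is not defined. Then $\sum_kd_{n,k}^2\le1$. List the cells in decreasing order of $d_{n,k}$, and let $\omega_{n,r}$ be the center of the $r$th cell. All cells after the $r$th have $d_{n,k}\le r^{-1/2}$.

Pass to a subsequence along which all the numbers $n|\omega_{n,r}\pm\omega_{n,r'}|$ converge in $[0,\infty]$. Call $r$ and $r'$ equivalent if one of the two limits is finite. From each class, take the sequence $\omega_{n,r}$ with the smallest $r$. If $n|2\omega_{n,r}|$ is bounded, replace $\omega_{n,r}$ by the nearest point of $\{0,\pi\}^d$, which is constant along a further subsequence. We obtain pairwise separated frequencies. For every $r$, there is $R$ such that the first $r$ cells eventually belong to $N_n(R)$. This proves \eqref{eq:exhaust}.

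Along a further subsequence, all local spectra exist and Lemma~\ref{lem:split} applies. We may also assume that $\frac12\tr(\ddot A_n^a\ddot A_n^{a'})$ converges for all $a$ and $a'$, and we call the limit $\Gamma(a,a')$. By \eqref{eq:split} and Lemma~\ref{lem:gauss}(i),
\[
\ell_n(a)=\Lambda(\dot A_n^a)+\Lambda(\ddot A_n^a)+o_\P(1),
\]
and the two processes on the right are independent. By Lemma~\ref{lem:gauss}(i), the first converges to $\Lambda(A^a)=\sum_j\Lambda(A_j^a)$, and this series converges in $L^2$. By Lemma~\ref{lem:gauss}(iii), the second converges to $Z(a)-\frac12\Gamma(a,a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lindeberg}]
Let $(\la_n)$ be any sequence in $\T$, and let $\si$ be a local spectrum along a subsequence. By \eqref{eq:poisson}, the expression in \eqref{eq:lindeberg} at $\la=\la_n$ converges along this subsequence to $|\int\widehat\psi\,d(\si^a-\si^0)|$. Thus \eqref{eq:lindeberg} holds if and only if all these integrals vanish.

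The function $\widehat\vp\,\overline{\widehat{\vp'}}$ is the Fourier transform of the cross-correlation of $\vp$ and $\vp'$. For $\vp,\vp'\in C_c^\infty((0,1)^d)$, these cross-correlations span a dense subspace of $C_c^\infty((-1,1)^d)$. To see this, split $\psi$ into pieces of small support and let $\vp'$ be an approximate identity. Consequently, \eqref{eq:lindeberg} holds if and only if the limit in \eqref{eq:gram} never depends on $a$.

In that case, all $A_j^a$ vanish and every limit is Gaussian. Conversely, suppose that every limit is Gaussian. The fourth cumulant of the right side of \eqref{eq:limit} is $3\tr B^4$ with $B=I-(I+A^a)^{-1}$. So $A^a=0$ in every application of Lemma~\ref{lem:split}, and \eqref{eq:split} gives $\|A_n^a\|_\op\to0$. Hence $\langle A_n^ap_n^\vp,p_n^{\vp'}\rangle\to0$, and the limit in \eqref{eq:gram} does not depend on $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:whittle}]
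We may assume that $\cA$ is finite. Let $(h_n)$ be slowly varying. For any fixed $L$, the oscillation of $h_n$ over distances $L/n$ also tends to zero in $[\cdot]_n$. This implies $\sup|h_n|\to0$, since otherwise $|h_n|$ would be bounded below on arbitrarily many cells. Therefore $\eta_n^a=\mu_n^a-\mu_n$ satisfies the hypotheses of Lemma~\ref{lem:split}. It remains to compute the limit of $\frac12\tr(\ddot A_n^a\ddot A_n^{a'})$. We regard all operators as acting on $\cP_n$.

By \eqref{eq:split}, the operator $E_n=\ddot A_n^a-A_n(h_n^a\mu_n)$ differs from $A_n(\zeta_n^a)-\dot A_n^a$ by $o(1)$ in the Hilbert--Schmidt norm. The first expression has bounded Hilbert--Schmidt norm and vanishing operator norm. The second is, for every $\eps>0$, eventually within $\eps$ in the Hilbert--Schmidt norm of operators with trace norm at most $K_\eps$. For $A_n(\zeta_n^a)$, this follows from \eqref{eq:tight} and Lemma~\ref{lem:bounds}, by restricting $\zeta_n^a$ to the cells in $N_n(R)$. For $\dot A_n^a$, it follows from \eqref{eq:split}. Hence
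\[
\|E_n\|_\HS^2\le K_\eps\|E_n\|_\op+2\eps\|E_n\|_\HS
\]
for large $n$, and $\|E_n\|_\HS\to0$. By polarization, it now suffices to show that
\begin{equation}\label{eq:trace}
\|A_n(h_n\mu_n)\|_\HS^2-(n/2\pi)^d\int h_n^2\,d\la\to0
\end{equation}
for every slowly varying $(h_n)$.

Fix $L$ and partition $\T$ into congruent cubes $W_i$ of side $2\pi L_n/n$, where $L\le L_n\le2L$. Replace $h_n$ on $W_i$ by its value $h_{n,i}$ at the center. By slow variation and Lemma~\ref{lem:bounds}, this changes both terms of \eqref{eq:trace} by $o(1)$. The second term becomes $L_n^d\sum_ih_{n,i}^2$, which is bounded. The first becomes $\sum_{i,l}h_{n,i}h_{n,l}\tr(C_{W_i}C_{W_l})$. These traces are nonnegative and $\sum_lC_{W_l}=I$. Therefore
\[
\Bigl|\sum_{i,l}h_{n,i}h_{n,l}\tr(C_{W_i}C_{W_l})-\sum_ih_{n,i}^2\tr C_{W_i}^2\Bigr|\le\sum_ih_{n,i}^2\bigl(\tr C_{W_i}-\tr C_{W_i}^2\bigr).
\]
Now \eqref{eq:trace} follows from Lemma~\ref{lem:landau}, by letting $n\to\infty$ and then $L\to\infty$.
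\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Consider an array in the stated class. Separation allows at most $2^d$ real frequencies. The first two conditions pass to vague limits, with modified constants, by the portmanteau theorem and \eqref{eq:temp}. For the third, use the lower semicontinuity of total variation on open sets. Together with \eqref{eq:temp}, separation and Fatou's lemma, it bounds the sum by $K\liminf\|\mu_n^a-\mu_n\|_n^2$.

Conversely, let $\Gamma$ and the $\si_j$ be given. Multiply each family $\si_j$ by a constant so that $\si_j^0([-\pi,\pi]^d)=1$. Choose constant, pairwise separated frequencies $\la^j$ of the correct types, at positive distance from a nonempty symmetric open set $O\subset\T$. Let $R_n\to\infty$ slowly. We call the open cubes of side $2R_n/n$ around $\pm\la^j$, $j\le R_n$, the windows. They can be assumed to be at distance at least $R_n/n$ from each other and from $O$. On the window around $\la^j$, let $\mu_n^a$ be the image of $\si_j^a$ under $\omega\mapsto\la^j+\omega/n$, and reflect this to $-\la^j$.

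On the windows, define the even function $g$ by $g(\la^j+\omega/n)=\log\si_j^0(\omega+[-\pi,\pi]^d)$. It is Lipschitz, with a constant $K_1$ independent of $n$, for the metric that equals $1+\log(1+n|\la-\la'|)$ when $\la\ne\la'$. Within a window, this is \eqref{eq:temp}. Between windows, it holds because $|g|\le K\log R_n$. Extend $g$ to the rest of $\T$ by
\[
g(\la)=\inf_{\la'}\bigl\{g(\la')+K_1(1+\log(1+n|\la-\la'|))\bigr\},
\]
where $\la'$ ranges over the windows. The extension is even and has the same Lipschitz constant. If there are no factors $\cC(\si_j)$, take $g=0$.

Since $\cA$ is finite, there are smooth even functions $\Psi^a$ supported in $O$ with $\Psi^0=0$ and $\int\Psi^a\Psi^{a'}d\la=2(2\pi)^d\Gamma(a,a')$. Outside the windows, give $\mu_n^a$ the density $n^de^{g}(1+n^{-d/2}\Psi^a)$. Then $\mu_n^a(I_n(\la))\asymp e^{g(\la)}$, and both parts of \eqref{eq:temp} hold for every $a$. The hypotheses of Proposition~\ref{prop:cont}(i) and Theorem~\ref{thm:whittle} hold with $h_n^a=n^{-d/2}\Psi^a$, where the third condition on the $\si_j$ gives $\|\zeta_n^a\|_n=O(1)$ and \eqref{eq:tight}. The local spectrum at $\la^j$ is a constant multiple of $\si_j$. Hence the limit is \eqref{eq:product}.
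\end{proof}

\subsection{Proof of Theorem~\ref{thm:MLE}}

We follow the scheme of \citet[Chapter~I]{IH81}. Fix an integer $m>M$ and put $Z_n(u)=e^{\ell_n(u)/m}$. Expectations are taken under $\P_n^0$.

\emph{Increments.} Let $I+A$ be the covariance operator of $\P_n^{u'}$ relative to $\P_n^u$. A change of measure gives
\[
\E|Z_n(u)-Z_n(u')|^m=\E|1-e^{\Lambda(A)/m}|^m\le\E\bigl[|\Lambda(A)|^m(1+e^{\Lambda(A)})\bigr].
\]
If $\|A\|_\HS\le\frac12$, then $\E e^{2\Lambda(A)}=\prod_i(1-\varrho_i^2)^{-1/2}\le K$. By Lemma~\ref{lem:gauss}(i) and the Cauchy--Schwarz inequality, the right side is then at most $K\|A\|_\HS^m$. The left side never exceeds $2^m$. Hence (a), (b) and Lemma~\ref{lem:bounds} yield
\[
\|Z_n(u)-Z_n(u')\|_{L^m}\le K(1+|u|)^B|u-u'|\qquad(u,u'\in U_n).
\]
Let $S\subset U_n$ have diameter at most $\delta$ and lie in the ball of radius $r$. Since $m>M$, chaining (\citealp[Theorem~2.2.4]{VW96}) gives
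\begin{equation}\label{eq:chain}
\Bigl\|\sup_{u,u'\in S}|Z_n(u)-Z_n(u')|\Bigr\|_{L^m}\le K(1+r)^B\delta.
\end{equation}

\emph{Affinities.} Let $|u|$ be large, and suppose that $\mu_n^u\ge(1+\eps)\mu_n^0$ on the cube from (c). Since $L^d\eps^2$ is large, Lemma~\ref{lem:landau}(i) provides a subspace of dimension at least $(L/2)^d$ on which
\[
\int|p|^2d\mu_n^u\ge(1+\eps)(1-KL^{-d})\|p\|^2\ge(1+\eps/2)\|p\|^2.
\]
By the min-max principle and \eqref{eq:affinity},
\begin{equation}\label{eq:hell}
\E\,e^{\ell_n(u)/2}\le e^{-cL^d\eps^2}\le e^{-c|u|^\beta}.
\end{equation}
In the other case of (c), exchange the two measures. This does not change the affinity.

\emph{Tails.} Cover $\{u\in U_n:r\le|u|\le r+1\}$ by $K(r/\delta)^M$ sets of diameter at most $\delta$. By \eqref{eq:chain}, \eqref{eq:hell} and Markov's inequality, the probability that $Z_n>\frac12$ somewhere on this shell is at most
\[
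K(r/\delta)^M\bigl(e^{-cr^\beta}+r^{Bm}\delta^m\bigr).
\]
Take $\delta^m=e^{-cr^\beta}$ and sum over the shells. With new constants,
\begin{equation}\label{eq:tail}
\P_n^0\Bigl(\sup_{|u|\ge r}Z_n(u)>\tfrac12\Bigr)\le Ke^{-cr^\beta}.
\end{equation}
Since $Z_n(0)=1$, this proves the tail bound for $\widehat u_n$.

\emph{Convergence.} On a bounded subset of $U$, a covering argument and \eqref{eq:chain} show that the modulus of continuity of $Z_n$ at scale $\delta$ is $O(\delta^{1-M/m})$ in $L^m$. Together with (d), this shows that $Z_n$ converges weakly, uniformly on compact subsets of $U$, to a continuous version of $e^{\ell/m}$. The limit inherits \eqref{eq:tail}, so it attains its maximum. If the maximizer is unique, the argmax theorem (\citealp[Theorem~3.2.2]{VW96}) gives $\widehat u_n\to\widehat u$ in distribution. The tail bound makes all powers of $|\widehat u_n|$ uniformly integrable. \qed

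\end{document}
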